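\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Theorem}[thm]{Theorem}
\newtheorem{Corollary}[thm]{Corollary}
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Proposition}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\Act}{\mathcal{A}}
\newcommand{\pa}{\partial}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ECH}{\mathit{ECH}}

\title{Poincar\'e recurrence for Legendrian knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Lambda$ be a Legendrian knot in a closed contact three-manifold, and consider the set of times at which the Reeb flow carries some point of $\Lambda$ back to $\Lambda$. We show that this set has bounded gaps as soon as it has an isolated point other than zero, which covers the non-degenerate, Morse--Bott and real analytic cases. It follows that for every contact form and every Legendrian knot, the number of distinct lengths of Reeb chords grows at least linearly. We also prove a quantitative recurrence theorem for arbitrary strict contactomorphisms. The proofs rest on a packing inequality for Reeb thickenings of pairs of pants and one-holed tori, which we obtain from embedded contact homology and a degeneration of the almost complex structure.
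\end{abstract}

\maketitle

\section{Introduction}\label{Sec:intro}
Hutchings and Taubes \cite{HT1,HT2} proved Arnold's chord conjecture in dimension three: a Legendrian knot in a closed contact three-manifold always has a Reeb chord. More recently, Colin, Hryniewicz and Rechtman \cite{CHR} found infinitely many chords when the Reeb flow has a Birkhoff section, and by \cite{BS} such a section always exists. This paper concerns the \emph{times} at which the knot comes back. For a set of positive volume, Poincar\'e's pigeonhole argument shows that the return times have bounded gaps, with a frequency controlled by the volume. A knot has no volume, and a general closed curve need never return. We show that a Legendrian knot nevertheless recurs as if it had a definite volume.

Let $Y$ be a closed connected three-manifold with a contact form $\lambda$, contact structure $\xi$ and Reeb flow $\phi^t$. The \emph{chord spectrum} of a Legendrian knot $\Lambda\subset Y$ is
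\[
\Sp(\Lambda)=\{t\in\R\ \colon\ \phi^t(\Lambda)\cap\Lambda\neq\varnothing\}.
\]
This is a closed symmetric set in which $0$ is isolated, and its positive elements are the lengths of the Reeb chords. Write $N_\Lambda(L)\le\infty$ for the number of elements of $\Sp(\Lambda)\cap(0,L]$.

\begin{Theorem}\label{Thm:gaps}
If $\Sp(\Lambda)$ has an isolated point other than $0$, then there is $G>0$ such that every interval of length $G$ meets $\Sp(\Lambda)$.
\end{Theorem}

The set of chord lengths is closed, and is non-empty by \cite{HT1,HT2}, so the hypothesis holds whenever it is countable. Locally the lengths are critical values of functions of one variable. The theorem therefore applies if the chords are non-degenerate or Morse--Bott, and if $\lambda$ and $\Lambda$ are real analytic. Nothing is assumed about $\xi$ or about the closed Reeb orbits. We do not prove bounded gaps in the remaining case, where the lengths form a perfect set. In that case $N_\Lambda(L)$ is eventually infinite, so the following consequence needs no hypothesis.

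\begin{Corollary}\label{Cor:linear}
For every contact form on $Y$ and every Legendrian knot $\Lambda$,
\[
\liminf_{L\to\infty}N_\Lambda(L)/L>0.
\]
\end{Corollary}

The Hopf flow shows that linear growth is the best possible. Faster growth of the number of chords is known for particular Legendrians under topological hypotheses, see for example \cite{ACH,FS}. Birkhoff sections play no role below. They sort chords by crossing number, which determines the length at best up to a bounded factor.

Both results come from a quantitative statement. Call a chord length $h$ \emph{$\rho$-isolated} if
\[
\Sp(\Lambda)\cap[-\rho,\rho]=\{0\}\quad\text{and}\quad \Sp(\Lambda)\cap[h-\rho,h+\rho]=\{h\}.
\]
A \emph{strict contactomorphism} is a diffeomorphism of $Y$ which preserves $\lambda$.

\begin{Theorem}\label{Thm:recurrence}
There is a constant $C$, depending only on $(Y,\lambda)$, with the following property. Let $\Lambda$ have a $\rho$-isolated chord length $h$, where $0<\rho\le 1$ and $\phi^h(\Lambda)\neq\Lambda$. Given strict contactomorphisms $\psi_1,\dots,\psi_k$ with $k>C/\rho^2$, there are indices $i\neq j$ and a number $t$ within distance $\rho$ of $\{0,\pm h\}$ such that
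\[
\phi^t\psi_i(\Lambda)\cap\psi_j(\Lambda)\neq\varnothing.
\]
Moreover, $\liminf_{L\to\infty} N_\Lambda(L)/L\ge \rho/(6C)$.
\end{Theorem}

In particular, for a single strict contactomorphism $\psi$, the integers $n$ for which $\Lambda$ and $\psi^n(\Lambda)$ are joined by a Reeb segment of length at most $h+\rho$ have bounded gaps and lower density at least $\rho^2/C$. This is a Legendrian counterpart of the Lagrangian Poincar\'e recurrence conjecture of Ginzburg and Viterbo, see \cite{GG}. That conjecture is false in general \cite{BrSh}. Polterovich and Shelukhin \cite{PS} derived cases of it from obstructions to packing, and our theorem also comes from such an obstruction.

A \emph{Liouville surface} is a compact connected surface $R\subset Y$ on which $d\lambda$ is an area form, and on whose oriented boundary $\lambda$ is positive. We say that $R$ \emph{spans a block of height $T$} if the map $(x,\tau)\mapsto\phi^\tau(x)$ is injective on $R\times[-T,T]$. The block is the image of this map.

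\begin{Theorem}\label{Thm:packing}
There is a constant $C_0$, depending only on $(Y,\lambda)$, such that if $k$ Liouville surfaces of Euler characteristic $-1$ span pairwise disjoint blocks of height $T\le 1$, then $k\le C_0/T^2$.
\end{Theorem}

The blocks may have arbitrarily small volume and arbitrarily complicated geometry. This is what lets us pass to knots. An isolated chord length $h$ gives a Legendrian graph close to $\Lambda\cup\phi^h(\Lambda)$, and arbitrarily thin ribbons of such graphs span blocks of one fixed height, see Section \ref{Sec:blocks}.

The two surfaces of Euler characteristic $-1$ require different arguments. For one-holed tori we use an index computation in embedded contact homology (ECH), following the treatment of ball packings in a symplectization by Cristofaro-Gardiner, Hutchings and Ramos \cite{CGHR}. For pairs of pants that computation gives nothing. Instead we take a holomorphic curve with one point constraint over each block. It has action $O(\sqrt{k})$ and Euler characteristic at least $-2k-O(\sqrt k)$. Once the complex structures on the surfaces have long enough necks, the curve contains a branched cover of all but $O(\sqrt{k}/T)$ of the pairs of pants. By Stokes' theorem each of these lowers the Euler characteristic by at least $4$, which bounds $k$.

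Thickening a Legendrian by the Reeb flow to get an embedding problem in the symplectization goes back to Mohnke \cite{Mohnke}. The idea of drawing obstructions from the topology of ECH curves is due to Hutchings \cite{Hbeyond}, and we control that topology by an estimate of the kind used in \cite{CGHP}. The estimate needs $c_1(\xi)$ to be torsion. We remove this assumption in Section \ref{sec:nontorsion} by a surgery along closed Reeb orbits. Section \ref{Sec:examples} discusses the sharpness of the results.

\section{Liouville surfaces from isolated chords}\label{Sec:blocks}
The purpose of this section is to turn an isolated chord length into thin blocks of a definite height.

\subsection{Conventions for blocks}
If $R$ is a surface transverse to the Reeb field, we write $\beta=\lambda|_R$ and orient $R$ by $d\beta$. On $R\times[-T,T]$ the contact form pulls back to $d\tau+\beta$. For a small function $g$ on $R$, the surface
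\[
R^g=\{\phi^{g(x)}(x)\ \colon\ x\in R\}
\]
is identified with $R$ and carries the form $\beta+dg$.

If $R$ is a Liouville surface, its Liouville flow $Z^t$ is defined for $t\le 0$ and satisfies $(Z^t)^*\beta=e^t\beta$. Each $Z^t(R)$ is again a Liouville surface. Their intersection, the \emph{skeleton}, is compact and has area zero. Being a collection of Liouville surfaces with disjoint blocks of height $T$ is an open condition on the contact form in the $C^\infty$-topology.

\subsection{A Legendrian graph and its ribbon}

\begin{Proposition}\label{Prop:block}
Let $h$ be a $\rho$-isolated chord length of $\Lambda$ with $\phi^h(\Lambda)\ne\Lambda$. Then every neighborhood of $K=\Lambda\cup\phi^h(\Lambda)$ contains a Liouville surface of Euler characteristic $-1$ which spans a block of height $T=\rho/8$.
\end{Proposition}

\begin{proof}
By hypothesis,
\begin{equation}\label{eq:nochord}
\phi^t(K)\cap K=\varnothing\quad\text{for }0<|t|\le 8T.
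\end{equation}
The Legendrian neighborhood theorem and the flow therefore give an embedded neighborhood
\[
\mathcal U=S^1\times[-\epsilon_0,\epsilon_0]\times[-4T,4T],\qquad \lambda=dz-y\,dx,\qquad \Lambda=\{y=z=0\},
\]
in which $K$ meets the annulus $\{y=0\}$ only in $\Lambda$. Let $e$ be a component of $\phi^h(\Lambda)\setminus\Lambda$. It is an open arc whose ends converge to points of $\Lambda$, possibly the same point. It may be tangent to $\Lambda$ there to infinite order, so we begin by replacing its ends.

Fix $q\in e$, and let $\epsilon$ be a small regular value of $|y|$ on $e\cap\mathcal U$. Let $e_\epsilon$ be the component of $e\setminus(\mathcal U\cap\{|y|<\epsilon\})$ which contains $q$. As $\epsilon\to0$ these compact arcs exhaust $e$. For small $\epsilon$, the arc $e_\epsilon$ meets $\mathcal U\cap\{|y|\le\epsilon\}$ only at its endpoints, where it is transverse to $\{|y|=\epsilon\}$. The $z$-coordinates of the endpoints tend to $0$, and by \eqref{eq:nochord} their $(x,y)$-projections are distinct.

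Continue the two projected ends by disjoint embedded arcs of bounded length, along which $|y|$ decreases strictly to $0$ and $x$ is eventually constant. Lift these to Legendrian arcs extending $e_\epsilon$. The new endpoints have heights $z_\pm$ which tend to $0$ with $\epsilon$. Now cut the arc at $q$, move its two halves by $\phi^{-z_\pm}$, and rejoin them. For the last step, use a fixed Darboux flow box of time length $8T$, centered at $q$, which meets $K$ only in a short subarc of $e$, and insert the $1$-jet of a function interpolating between the constants $-z_-$ and $-z_+$. This is a $C^\infty$-small change.

The union of $\Lambda$ and the new arc is an embedded trivalent Legendrian graph $\Theta$ with $\chi(\Theta)=-1$, and it lies arbitrarily close to $K$. For small $\epsilon$ it has no Reeb chord of length at most $3T$. Indeed, the part of $\Theta$ in $\mathcal U\cap\{|y|\le\epsilon\}$, and the part in the flow box at $q$, have small height and project injectively along the flow. The remaining part is obtained from a subset of $K$ by short Reeb translations of two disjoint arcs, so \eqref{eq:nochord} applies to it.

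Let $F\supset\Theta$ be a surface transverse to the Reeb field, consisting of a thin annulus in $\{z=0\}$ and a band along the new arc. The flow is injective on $\Theta\times[-\frac32T,\frac32T]$ and is a local diffeomorphism on $F\times\R$. After shrinking $F$, it therefore embeds $F\times[-\frac32T,\frac32T]$.

Let $R$ be a thin regular neighborhood of $\Theta$ in $F$. Since $\beta$ vanishes on the edges of $\Theta$, its integral over a component of $\pa R$ is the area between that component and $\Theta$, which is positive. We may take $\pa R$ to consist of arcs $C^1$-close to the edges and of short arcs near the vertices, so that $\int_{\pa R}|\beta|$ is as small as we like. On each boundary circle there is then a function $g$, with $|g|\le 2\int_{\pa R}|\beta|$, for which $\beta+dg$ is positive. Extend $g$ to $R$ with the same bound. Then $R^g$ is the required surface.
\end{proof}

\section{Holomorphic curves through many points}\label{Sec:ech}
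Here we collect the results on ECH that we use, and deduce a bound on the topology of curves with point constraints. A general reference is \cite{Hnotes}.

\subsection{Embedded contact homology}
We use $\Z/2$-coefficients. For a non-degenerate contact form, $\ECH(Y,\lambda)$ is the homology of a complex generated by certain finite sets of simple closed Reeb orbits with multiplicities. It is filtered by the total period, or action, $\Act$, and it splits according to the total homology class $\Gamma\in H_1(Y)$. If $c_1(\xi)+2\mathrm{PD}(\Gamma)$ is torsion, the ECH index $I$ depends only on the orbit sets and gives a relative $\Z$-grading. Such a class $\Gamma$ always exists. There is a chain map $U$ of degree $-2$ which does not increase action. For a disconnected manifold the complex is the tensor product of those of the components, with one $U$-map for each factor.

An almost complex structure $J$ on $\R\times Y$ is \emph{adapted} if it is invariant under translation of the $\R$-coordinate $s$, sends $\pa_s$ to the Reeb field, and restricts to a $d\lambda$-compatible complex structure on $\xi$. It is \emph{regular} if all somewhere injective curves are transversely cut out. We need four facts.

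\begin{itemize}
\item[(E1)] If $c_1(\xi)+2\mathrm{PD}(\Gamma)$ is torsion, there are non-zero homogeneous classes $\sigma_0,\sigma_1,\dots$ in the summand $\Gamma$ with $U\sigma_{k+1}=\sigma_k$. Let $a_k(\lambda)$ be the least action needed to represent $\sigma_k$. These numbers extend $C^0$-continuously to all contact forms for $\xi$, and $a_k(f\lambda)\le(\max f)\,a_k(\lambda)$, see \cite[Section 2]{CGH}. By \cite[Theorem 1.3]{CGHR}, there is $c=c(\lambda)$ with $a_k(\lambda)\le c\sqrt k$ for all $k\ge1$.

\item[(E2)] An exact symplectic cobordism between closed non-degenerate contact three-manifolds, possibly disconnected or empty, induces a map on ECH which respects the action filtration. These maps are compatible with composition and disjoint union, and are isomorphisms for product cobordisms. The map of a connected cobordism intertwines the $U$-map of any positive boundary component with that of any negative one. See \cite[Theorem 1.9]{HT2}, \cite[Theorem 2.3]{Hquant} and \cite[Section 3]{CGHR}.

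\item[(E3)] Let $\lambda$ be non-degenerate and $J$ adapted, and fix $k$ points of $\R\times Y$. Then $U^k$ is induced by a chain map whose coefficient from $\alpha_+$ to $\alpha_-$ vanishes unless there is a broken $J$-holomorphic current from $\alpha_+$ to $\alpha_-$, one level of which contains all $k$ points. This is the holomorphic curve axiom with point constraints for the trivial cobordism, see \cite[Section 6]{Hspec} and \cite[Section 6]{Halt}. By compactness for currents, neither $J$ nor the points need be generic.

\item[(E4)] Let $\lambda$ be non-degenerate, $J$ adapted and regular, and $\mathcal C$ a $J$-holomorphic current. Form a somewhere injective curve $u$ by discarding the trivial cylinders of $\mathcal C$, and replacing each other component of multiplicity $d$ by itself and $d-1$ generic $\R$-translates. Then $0\le\ind(u)\le I(u)\le I(\mathcal C)$, where $\ind$ is the Fredholm index. See the proof of \cite[Proposition 3.7]{Hnotes}.
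\end{itemize}

When $c_1(\xi)$ is torsion we always take $\Gamma=0$.

\subsection{A bound on the Euler characteristic}
Suppose that $c_1(\xi)$ is torsion, and fix a trivialization of a tensor power of $\xi$. Every closed orbit $\gamma$, simple or not, then has a rotation number $\rot(\gamma)\in\R$, the mean number of turns of the linearized flow per period. We call $\lambda$ \emph{$\kappa$-bounded} if all closed orbits satisfy
\begin{equation}\label{eq:bounded}
\kappa\,\Act(\gamma)>1\quad\text{and}\quad \kappa\,\Act(\gamma)>|\rot(\gamma)|.
\end{equation}
By compactness of $Y$, this holds for some $\kappa$.

\begin{Lemma}\label{Lem:curve}
Let $\lambda$ be non-degenerate, let $A>a_k(\lambda)$, and assume \eqref{eq:bounded} for the orbits of action at most $A$. Let $J$ be adapted and regular, and fix $k$ points of $\R\times Y$ which do not lie over closed orbits. Then there is a $J$-holomorphic curve $u\colon\Sigma\to\R\times Y$ through these points, possibly disconnected, whose positive ends have total action at most $A$, and such that
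\[
-\chi(\Sigma)\le 2k+6\kappa A.
\]
\end{Lemma}

\begin{proof}
Apply the chain map of (E3) to a homogeneous cycle of action less than $A$ representing $\sigma_k$. The image represents $\sigma_0\neq0$, so it contains a generator whose degree is lower by $2k$. This gives a broken current of total ECH index $2k$. The index is additive, and is non-negative on each level by (E4). Hence the level $\mathcal C$ through the points has $I(\mathcal C)\le 2k$.

The curve $u$ associated to $\mathcal C$ in (E4) still contains the points and has $\ind(u)\le2k$. Its positive ends have total action at most $A$, and so do its negative ends. The Fredholm index formula reads
\[
\ind(u)=-\chi(\Sigma)+\sum_{\text{positive ends}}\mu(\gamma)-\sum_{\text{negative ends}}\mu(\gamma),
\]
where $\mu\in\Q$ is the Conley--Zehnder index relative to the fixed trivialization. Since $|\mu(\gamma)-2\rot(\gamma)|\le1$, we have $|\mu(\gamma)|\le3\kappa\Act(\gamma)$. Summing over the ends gives the bound.
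\end{proof}

For such a curve the forms $u^*d\lambda$ and $u^*(ds\wedge\lambda)$ are non-negative, and Stokes' theorem gives
\begin{equation}\label{eq:energy}
\int_\Sigma u^*d\lambda\le A,\qquad \int_{u^{-1}\{|s|<T\}}u^*(ds\wedge\lambda)\le 2TA.
\end{equation}

\section{Packing one-holed tori}\label{Sec:tori}
For a one-holed torus, the symplectization of the block contains a Liouville domain on whose boundary $U$ vanishes in low action. This leads to the following bound, which holds for any contact structure.

\begin{Proposition}\label{Prop:tori}
If $k$ Liouville one-holed tori span disjoint blocks of height $T$, then $kT\le 2a_k(\lambda)$.
\end{Proposition}

\subsection{A Liouville domain over a block}
Let $R$ be one of the surfaces. On $(-1,0)\times R\times(-T,T)$, the change of variables $p=e^s$, $x'=Z^s(x)$ transforms $e^s\lambda$ into $p\,d\tau+\beta$. The image contains a neighborhood of $R'\times(e^{-1},1)\times(-T,T)$, where $R'=Z^{-1}(R)$. The rectangle has area greater than $T$, so it contains an area-preserving copy of the disk $\{\zeta\in\C\colon \pi|\zeta|^2\le T\}$.

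Off the skeleton of $R'$, write $\beta=v\,d\theta$, with $0<v\le1$ and $\pa R'=\{v=1\}$. Let $H(v)$ be a convex function which vanishes for $v\le\frac14$ and equals $2v-1$ for $v\ge\frac34$, extended by zero over the skeleton. Put
\[
X=\{\mathcal H\le 1\},\qquad \mathcal H=H+\pi|\zeta|^2/T,
\]
with Liouville form $\beta+\frac12|\zeta|^2d\arg\zeta$. Near $X$ this form differs from $e^s\lambda$ by an exact form.

\begin{Lemma}\label{Lem:Uzero}
The set $X$ is a Liouville domain. After a small perturbation making $\pa X$ non-degenerate, the chain map $U$ of $\pa X$ vanishes on all generators of action less than $T/2$.
\end{Lemma}

\begin{proof}
On $\pa X$, the derivative of $\mathcal H$ along the Liouville field is $vH'-H+1$, which is at least $1$ by convexity. Thus $X$ is a Liouville domain, and the Reeb field of $\pa X$ is the Hamiltonian field of $\mathcal H$ divided by this function. The Hamiltonian flow rotates $\zeta$ with period $T$, so closed Reeb orbits with $\zeta\neq0$ have action at least $T$.

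The only other simple orbit is $\gamma=\pa R'\times\{0\}$. Let $b$ be its action. Along $\gamma$ the contact planes are the $\zeta$-planes, and the linearized flow rotates them by $b/(2T)$ turns per period. The covers of $\gamma$ of action less than $T$ are therefore non-degenerate and elliptic, with Conley--Zehnder index $1$ in the trivialization given by $\zeta$. After a small perturbation, every generator of action less than $T/2$ is a power $\gamma^m$, $m\ge 0$, of the continuation of $\gamma$, and these indices are unchanged.

The orbit $\gamma$ bounds the page $\pa X\cap\{\zeta\in[0,\infty)\}$, a copy of $R$ whose interior is transverse to the flow. Along $\gamma$, the inward normal of the page is constant in our trivialization. Hence the page has relative Chern number $\chi(R)=-1$. Its relative self-intersection number is $0$, since rotating $\zeta$ displaces its interior. Also $c_1=0$ on $\pa X$, because $TX$ is trivial. So the grading is integral, and
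\[
I(\gamma^m,\varnothing)=-m+0+m=0.
\]
All generators of action less than $T/2$ thus have the same degree, whereas $U$ lowers the degree by $2$ without increasing action.
\end{proof}

\subsection{Proof of Proposition \ref{Prop:tori}}
By openness and the continuity in (E1), we may assume that $\lambda$ is non-degenerate. Let $X_1,\dots,X_k\subset(-1,0)\times Y$ be the perturbed domains of Lemma \ref{Lem:Uzero}. They are disjoint, and each is a regular neighborhood of a graph. After adding an exact form to $e^s\lambda$, the complement of their interiors in $[-1,0]\times Y$ is a connected exact cobordism. It induces
\[
\Phi\colon\ECH(Y,\lambda)\longrightarrow\ECH(Y,e^{-1}\lambda)\otimes\bigotimes_{i=1}^k\ECH(\pa X_i).
\]
Gluing the $X_i$ back in gives a product cobordism, so $\Phi$ is injective by (E2). Writing $U_i$ for the $U$-map of $\pa X_i$, we get
\[
U_1\cdots U_k\,\Phi(\sigma_k)=\Phi(\sigma_0)\neq0.
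\]
By Lemma \ref{Lem:Uzero}, every cycle representing $\Phi(\sigma_k)$ contains a generator with action at least $T/2$ on each $\pa X_i$. Since $\Phi$ respects the filtration, $a_k(\lambda)\ge kT/2$. \qed

\section{Packing pairs of pants}\label{Sec:pants}
For a pair of pants the page above has ECH index $2$, and the proof of Lemma \ref{Lem:Uzero} breaks down. We show instead that a curve from Lemma \ref{Lem:curve} cannot contain many such pages.

\begin{Proposition}\label{Prop:pants}
Let $c_1(\xi)$ be torsion and let $\lambda$ be $\kappa$-bounded. If $k$ Liouville pairs of pants span disjoint blocks of height $T$, then
\[
k\le(1000/T+4\kappa)\,a_k(\lambda).
\]
\end{Proposition}

\subsection{Complex structures with long necks}\label{sec:necks}
Let $R$ be a Liouville pair of pants spanning a block of height $T$. Its completion $(\hat R,\hat\beta)$ is obtained by attaching $[0,\infty)\times\pa R$ with the form $e^rd\theta$, where $d\theta=\beta|_{\pa R}$. Write $R_c=R\cup\{0\le r\le c\}$. Choose a positively oriented complex structure on $\hat R$ for which $r+i\theta$ is holomorphic on the ends. Then $\hat R$ is the Riemann sphere with three punctures.

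There is a function $F\colon\hat R\to\C$ for which
\[
\nu=dF-i\hat\beta
\]
has type $(1,0)$. Indeed, on the ends $-e^r$ is a solution. Extend it arbitrarily over $R$. The error is a compactly supported $(0,1)$-form, which is $\bar\pa$-exact on the Riemann sphere. For the resulting solution, $F+e^r$ extends holomorphically over the punctures. Hence there is a constant $M$ such that, for all $\ell\ge0$,
\begin{equation}\label{eq:Fbounds}
|F|\le Me^\ell\quad\text{and}\quad \tfrac i2\nu\wedge\bar\nu\le Me^\ell\,d\hat\beta\quad\text{on }R_\ell.
\end{equation}

Fix $0<\delta<1$ with $M\delta\le T/4$. For any $\ell\ge1$, the Liouville flow identifies $R_\ell$ with $Z^{\log\delta}(R)\subset R$ in such a way that $\beta=\delta e^{-\ell}\hat\beta$. Over $R_\ell\times[-T,T]$, let $J$ be the adapted almost complex structure which lifts that of $R_\ell$ to $\xi$, as in sutured contact homology \cite{CGHH}. The projection $x$ to $R_\ell$ is then holomorphic. So is the function
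\[
w=s+i\tau+\delta e^{-\ell}F(x),\qquad\text{since}\qquad dw=(ds+i\lambda)+\delta e^{-\ell}\nu.
\]
By \eqref{eq:Fbounds} we have $|w-s-i\tau|\le T/4$. The set $V=\{|w|<T/2\}$ therefore lies in $\{|s|<T,\ |\tau|<T\}$, and $(x,w)$ identifies it with $R_\ell\times\Delta$, where $\Delta$ is the open disk of radius $T/2$.

For a holomorphic curve $u$, define
\[
E=\int_{u^{-1}(V)}\tfrac i2\,dw\wedge d\bar w.
\]
The formula for $dw$ and \eqref{eq:Fbounds} give
\begin{equation}\label{eq:Ebound}
E\le\int_{u^{-1}(V)}u^*\bigl(2\,ds\wedge\lambda+\tfrac T2\,d\lambda\bigr).
\end{equation}

\subsection{Curves of small energy}

\begin{Lemma}\label{Lem:cover}
Let $\ell>1+48A/\delta$. Let $u\colon\Sigma\to\R\times Y$ be a proper $J$-holomorphic curve without closed components and with $\int u^*d\lambda\le A$. Suppose that $u$ passes through a point of $V$ with $x\in R_0$ and $w=0$, and that $E\le T^2/100$. Then $u^{-1}(V)$ contains a compact subsurface $P$ with $\chi(P)\le-1$ and at least three boundary circles, on each of which $u^*\lambda$ has positive integral.
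\end{Lemma}

\begin{proof}
We first find a slice of the necks along which $w$ varies little. Let $0\le\eta(w)\le 1$ be a function with compact support in $\Delta$, equal to $1$ for $|w|\le T/4$, and with gradient at most $5/T$. For a regular value $c\in(0,\ell)$ of $r$ on $u^{-1}(V)$, orient $\{r=c\}$ by $d\theta$ and put
\[
n(c)=\int_{\{r=c\}}\eta^2\,d\theta,\qquad l(c)=\int_{\{r=c\}}\eta\,|dw|,\qquad m=\int_0^\ell n(c)\,dc.
\]
Both $w$ and $r+i\theta$ are holomorphic on the curve. The coarea formula and the Cauchy--Schwarz inequality give
\[
\int_0^\ell l(c)\,dc\le\sqrt{Em}.
\]
Stokes' theorem for $\eta^2d\theta$ gives in the same way
\[
|n(c)-n(c')|\le 10\sqrt{Em}/T.
\]
For $\ell-1\le r\le\ell$ we have $d\lambda\ge\frac\delta3\,dr\wedge d\theta$ on the curve, so $n(c')\le 3A/\delta$ for some regular value $c'$. Therefore $m\le 3A\ell/\delta+10\ell\sqrt{Em}/T$, which implies
\[
\sqrt m\le\sqrt{3A\ell/\delta}+10\ell\sqrt E/T.
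\]
It follows that
\[
\frac1\ell\int_0^\ell l(c)\,dc\le\sqrt{\frac{3AE}{\delta\ell}}+\frac{10E}{T}<\frac T{40}+\frac T{10}=\frac T8.
\]
Fix a regular value $c$ with $l(c)<T/8$. Call $t\in(0,T/4)$ \emph{good} if $|w|\neq t$ everywhere on $\{r=c\}$. The good radii have measure greater than $T/8$.

Let $P$ be a component of $u^{-1}(V)\cap\{x\in R_c\}$ through the given point. Its boundary lies in $\{r=c\}$, and $w\colon P\to\Delta$ is proper. We claim that $P$ is compact. This is clear if $w$ is constant on $P$. Otherwise, for good $t$, the set $w(P)\cap\{|w|=t\}$ is closed in the circle by properness, and open in it by the open mapping theorem. So it is either empty or the whole circle. If $w(P)$ contained every good circle, we would have
\[
E\ge\pi(T/8)^2>T^2/100.
\]
Hence $w(P)$ misses some good circle. Being connected and containing $0$, it lies inside that circle, which proves the claim.

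Since $\Sigma$ has no closed components, $\pa P\neq\varnothing$. The holomorphic map $x\colon P\to R_c$ is thus non-constant, with $x^{-1}(\pa R_c)=\pa P$, so it is a branched covering. Consequently $\chi(P)\le\chi(R_c)=-1$, and $P$ has at least three boundary circles. Each of them covers a component of $\pa R_c$ with positive degree, so $d\tau+\beta$ has positive integral over it.
\end{proof}

\subsection{Proof of Proposition \ref{Prop:pants}}
Fix $A>a_k(\lambda)$. Multiply $\lambda$ by a function $C^\infty$-close to $1$ so that it becomes non-degenerate. The blocks and the inequality $A>a_k(\lambda)$ persist. So does \eqref{eq:bounded} for orbits of action at most $A$, because such orbits are close to closed orbits of the original form, and action and rotation number are continuous.

Carry out the construction of Section \ref{sec:necks} in each block, with $\ell$ as in Lemma \ref{Lem:cover}, and extend $J$ generically over the rest of $Y$. Every closed orbit leaves the blocks, so every somewhere injective curve has injective points, near its ends, over the region where $J$ is unconstrained. We may therefore take $J$ regular, see \cite[Theorem 8.1]{Wendl}. In the $i$-th set $V_i$ choose a point with $x\in R_0$ and $w=0$ which does not lie over one of the countably many closed orbits. Let $u\colon\Sigma\to\R\times Y$ be the curve given by Lemma \ref{Lem:curve}.

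The sets $V_i$ are disjoint, so \eqref{eq:energy} and \eqref{eq:Ebound} give $\sum_iE_i\le5TA$. At most $500A/T$ of the $E_i$ exceed $T^2/100$. Lemma \ref{Lem:cover} thus provides
\[
k'\ge k-500A/T
\]
disjoint subsurfaces $P_i\subset\Sigma$. Let $Q$ be the complement of their interiors. It has at least $3k'$ boundary circles, and with the boundary orientation of $Q$ the integral of $u^*\lambda$ over each is negative. Since $u^*d\lambda\ge0$, Stokes' theorem shows that every component of $Q$ has a positive puncture. Hence a component with $b$ boundary circles has Euler characteristic at most $1-b$, and by \eqref{eq:bounded} there are at most $\kappa A$ components. We conclude that
\[
-\chi(\Sigma)=-\sum_i\chi(P_i)-\chi(Q)\ge k'+3k'-\kappa A.
\]
Comparison with Lemma \ref{Lem:curve} gives
\[
4k-2000A/T-\kappa A\le 2k+6\kappa A,
\]
so $k\le(1000/T+4\kappa)A$. Now let $A$ decrease to $a_k(\lambda)$. \qed

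\subsection{Non-torsion contact structures}\label{sec:nontorsion}
For general $\xi$ we change the manifold along a fixed link of closed orbits. Since blocks may come arbitrarily close to this link, the constants must not depend on the size of the neighborhood in which the form is altered.

\begin{Lemma}\label{Lem:surgery}
There are a finite union $B\subset Y$ of closed orbits, a closed connected contact manifold $(Y',\xi')$ containing $(Y\setminus B,\xi)$ with $c_1(\xi')$ torsion, and constants $\kappa,c'$, with the following property. For every neighborhood of $B$ in $Y$ there is a $\kappa$-bounded contact form $\lambda'$ for $\xi'$ which equals $\lambda$ on the complement of that neighborhood in $Y$, and satisfies $a_k(\lambda')\le c'\sqrt k$ for all $k\ge1$.
\end{Lemma}

\begin{proof}
Take $\Gamma$ as in (E1). Non-degenerate forms close to $\lambda$ have orbit sets in the class $\Gamma$ with uniformly bounded action. Passing to a limit, $\lambda$ has an orbit set in this class. Let $B$ be its support and $W$ the exterior of $B$. Since $c_1(\xi)=-2\mathrm{PD}(\Gamma)$ rationally, $c_1(\xi)$ vanishes on $H_2(W;\Q)$.

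The kernel of $H_1(\pa W;\Q)\to H_1(W;\Q)$ is a Lagrangian subspace. Every Lagrangian subspace is transverse to some coordinate Lagrangian subspace. We can therefore choose a meridian or a longitude on each boundary torus so that the chosen classes are independent in $H_1(W;\Q)$. Let $Y'$ be the Dehn filling along these curves. By the Mayer--Vietoris sequence, $H_2(W;\Q)\to H_2(Y';\Q)$ is onto. Any extension $\xi'$ of $\xi|_W$ then has torsion first Chern class.

Near a component of $B$ there are coordinates $(t,z)\in S^1\times\C$ in which
\[
\lambda=f\,(dt+\varrho\,d\vartheta),\qquad \varrho=\tfrac12|z|^2,\qquad\vartheta=\arg z,
\]
with $f=1$ and $df=0$ along $\{z=0\}$, see \cite[Lemma 2.3]{HWZ}. Thus $f=1+\varrho\,a(t,\vartheta)+O(|z|^3)$. Cut off the remainder in $\{|z|\le\epsilon\}$, so that it vanishes near $z=0$. This gives contact forms $\lambda_\epsilon$ on $Y$ which converge to $\lambda$ in $C^2$. Their Reeb fields are tangent to $B$ and uniformly bounded in $C^1$.

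View $W$ as $Y$ with each component of $B$ replaced by a torus $\{\varrho=0\}$, using $(t,\vartheta,\varrho)$ as smooth coordinates. Attach the union $N$ of the filling solid tori along collars $\{\varrho\le0\}$. The contact structure $\ker(dt+\varrho\,d\vartheta)$ extends over a solid torus of any slope, by continuing to rotate the planes as in a Lutz tube. Fix a contact form for the extension which equals $(1+\varrho a)(dt+\varrho\,d\vartheta)$ near $\pa N$. Together with $\lambda_\epsilon$, it defines a smooth contact form $\lambda'_\epsilon$ on $Y'$. These forms have the same kernel $\xi'$ and uniformly bounded ratios, so (E1) gives a uniform constant $c'$.

It remains to verify \eqref{eq:bounded} uniformly in $\epsilon$. The restriction of $\lambda'_\epsilon$ to $\pa N$ is the closed form $dt$, so $\pa N$ is invariant under the Reeb flow. A closed orbit is thus either an orbit of a fixed flow on $N$, or an orbit of $\lambda_\epsilon$ in $Y\setminus B$. The first kind is handled by compactness. For the second kind, the $C^1$-bound gives a uniform lower bound on periods.

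Rotation numbers depend only on the homotopy class of the trivialization over $Y\setminus B$. Near $B$ we may therefore assume that it differs from a trivialization which is smooth across $B$ by a rotation through an angle linear in $(t,\vartheta)$. The angular velocity of the linearized flow in the smooth trivialization is bounded by the $C^1$-bound. So are $\dot t$ and $\dot\vartheta$, the latter because $\dot z=O(|z|)$. Hence $|\rot(\gamma)|/\Act(\gamma)$ is uniformly bounded.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:packing}}
Each of the surfaces is a one-holed torus or a pair of pants. By Proposition \ref{Prop:tori} and (E1), the number of one-holed tori is at most $4c^2/T^2$.

Let $R$ be one of the pairs of pants, and let $B$ be as in Lemma \ref{Lem:surgery}. The block of $R$ meets $B$ in $(R\cap B)\times[-T,T]$, and $R\cap B$ is finite. The skeleton has area zero, so there is a Hamiltonian diffeomorphism $\varphi$ of $R$, supported in the interior and $C^1$-close to the identity, which moves $R\cap B$ off the skeleton. Write $\varphi^*\beta=\beta+dg$ with $|g|<T/2$. The skeleton of $R^g$ corresponds to the preimage under $\varphi$ of that of $R$, so it misses $B$. Shrinking $R^g$ by its Liouville flow gives a pair of pants whose block of height $T/2$ lies in the original block and is disjoint from $B$.

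Do this for all the pairs of pants, say $k_1$ of them. The new blocks are also blocks for one of the forms $\lambda'$ of Lemma \ref{Lem:surgery}. Proposition \ref{Prop:pants} gives
\[
k_1\le(2000/T+4\kappa)\,c'\sqrt{k_1}.
\]
Since $T\le1$, the theorem holds with $C_0=4c^2+(2000+4\kappa)^2c'^2$. \qed

\section{Recurrence}\label{Sec:recurrence}
With the packing inequality in place of finiteness of volume, we can now run Poincar\'e's argument.

\subsection{Proof of Theorem \ref{Thm:recurrence}}
Put $C=64C_0$, $T=\rho/8$ and $K=\Lambda\cup\phi^h(\Lambda)$. Suppose that there are no $i,j,t$ as in the statement. Strict contactomorphisms commute with the Reeb flow, so the compact sets $\psi_i(\phi^{[-T,T]}(K))$ are pairwise disjoint. The same is then true with $K$ replaced by a small neighborhood. Choose $R$ in this neighborhood by Proposition \ref{Prop:block}. The surfaces $\psi_i(R)$ span disjoint blocks of height $T$, so Theorem \ref{Thm:packing} gives $k\le C_0/T^2=C/\rho^2$. This proves the first assertion.

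For the second, consider the symmetric set
\[
D=\Sp(\Lambda)+\{0,\pm h\}+[-\rho,\rho].
\]
Taking $\psi_i=\phi^{t_i}$, we see that among more than $C/\rho^2$ real numbers, some two have their difference in $D$. Choose a maximal set $\{t_1,\dots,t_m\}$ in which no two distinct elements have their difference in $D$. Then $m\le C/\rho^2$, and maximality gives
\begin{equation}\label{eq:cover}
\R=\bigcup_{i=1}^m(t_i+D).
\end{equation}
Put $L_0=\max_i|t_i|+h+\rho$. Comparing measures in $[-L,L]$ yields
\[
2L\le 6m\rho\,\bigl(2N_\Lambda(L+L_0)+1\bigr).
\]
Hence $\liminf N_\Lambda(L)/L\ge1/(6m\rho)\ge\rho/(6C)$. \qed

\medskip
The same argument, applied to the powers of one strict contactomorphism $\psi$, covers $\Z$ by at most $C/\rho^2$ translates of the set of return times. This gives the statement about $\psi^n(\Lambda)$ made in Section \ref{Sec:intro}.

\subsection{Proofs of Theorem \ref{Thm:gaps} and Corollary \ref{Cor:linear}}
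Let $h>0$ be an isolated point of $\Sp(\Lambda)$. It is $\rho$-isolated for some $\rho\le1$. If $\phi^h(\Lambda)=\Lambda$, then $h\Z\subset\Sp(\Lambda)$. Otherwise \eqref{eq:cover} shows that every real number is within distance $L_0$ of $\Sp(\Lambda)$. This proves Theorem \ref{Thm:gaps}.

Bounded gaps imply linear growth. If no chord length is isolated, then the length of the chord provided by \cite{HT1,HT2} is a limit of other lengths, and $N_\Lambda(L)=\infty$ for large $L$. This proves Corollary \ref{Cor:linear}. \qed

\section{Sharpness and examples}\label{Sec:examples}
We end by testing the conclusions and hypotheses on examples.

For the Hopf flow of period $1$ on $S^3$, take a Legendrian knot whose projection to $S^2$ has finitely many double points. Its chord spectrum is a finite union of cosets of $\Z$. So the growth in Corollary \ref{Cor:linear} can be exactly linear, and the gaps in Theorem \ref{Thm:gaps} need not shrink.

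The exponent in Theorem \ref{Thm:packing} is optimal for every $(Y,\lambda)$. The proof of Proposition \ref{Prop:block} applies to the standard unknot in $(\R^3,dz-y\,dx)$ and produces a block there. Normalize its height to $1$ and rescale by $(x,y,z)\mapsto(\sqrt Tx,\sqrt Ty,Tz)$. The strict contactomorphisms
\[
(x,y,z)\mapsto(x+x_0,\ y+y_0,\ z+y_0x+z_0)
\]
then place a constant multiple of $T^{-2}$ disjoint copies in a fixed Darboux ball.

Compactness of $Y$ is needed, since the standard unknot in $\R^3$ has a single chord. So is the Legendrian condition, since the stable manifold of a hyperbolic closed orbit contains a closed curve which meets every flow line at most once.

Finally, Theorem \ref{Thm:packing} fails for disks: a flow box contains arbitrarily many disjoint blocks of one fixed height over small Liouville disks. For annuli, the corresponding statement would bound the number of components of a Legendrian link with no chord shorter than $T$. The count in Section \ref{Sec:pants} then has leading term $2k$ on both sides, and our method does not decide this case.

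\end{document}
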